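# Every Sidon set is a finite union of quasi-independent sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in any discrete abelian group, a Sidon set with Sidon constant $S$ that does not contain $0$ is a union of $O(S^2)$ quasi-independent sets. This settles the Sidon decomposition problem of Pisier, including the case of the integers. The bound is optimal up to a factor $\log S$. In torsion-free groups the pieces can be given any prescribed degree of independence, so every Sidon set is a finite union of sets with Sidon constant at most $1+\varepsilon$.

## 1. Introduction

Let $\Gamma$ be a discrete abelian group, written additively. A set $\Lambda\subset\Gamma$ is a *Sidon set with constant at most $S$* if
$$\sum_{e\in\Lambda}|c_e|\le S\sup_{\chi\in\widehat\Gamma}\Big|\sum_{e\in\Lambda}c_e\chi(e)\Big|$$
for all finitely supported complex $(c_e)$. Equivalently, every function on $\Lambda$ bounded by $1$ is interpolated by the Fourier transform of a measure of norm at most $S$. We always take $S\ge1$.

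A *relation* on $E\subset\Gamma$ is a finitely supported $a\in\mathbb Z^E$ with $\sum_e a_e e=0$. The set $E$ is *$m$-independent* if it has no nonzero relation with all $|a_e|\le m$. A $1$-independent set is called *quasi-independent*. This means that its finite subsets have distinct sums.

Quasi-independent sets are Sidon, and by Drury's theorem so are finite unions of them (see [GH]). The *decomposition problem* asks whether every Sidon set not containing $0$ is such a union. It is usually attributed to Pisier [P]. Its combinatorial form for the integers appears in Alon and Erdős [AE].

### Previous results

- Malliavin-Brameret and Malliavin [MM] gave a positive answer for groups of prime exponent. Work of Varopoulos and Bourgain [B1] extended this to squarefree exponents. In 2026 Lewko [Lw] settled all groups of bounded exponent, with a number of pieces depending on the exponent.
- Pisier [P] proved that $\Lambda\not\ni0$ is Sidon if and only if, for some $c>0$, every finite $A\subset\Lambda$ has a quasi-independent subset of size at least $c|A|$. See also [B2]. Iterating this splits $A$ into $O_S(\log|A|)$ quasi-independent sets.
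- Bourgain [B1] showed that finitely many pieces suffice to destroy all $\{0,\pm1\}$-relations up to any fixed length.
- Hare and Yang [HY] proved that Sidon sets in torsion-free groups are *proportionally* $m$-independent, and proportionally Sidon with constant $1+\varepsilon$.

Lewko describes the case $\Gamma=\mathbb Z$ as "perhaps the most well-known open problem in the subject".

### New results

**Theorem 1.** There is an absolute constant $C$ such that, in every discrete abelian group $\Gamma$, every Sidon set $\Lambda\subset\Gamma\setminus\{0\}$ with constant at most $S$ is a union of at most $CS^2$ quasi-independent sets.

**Theorem 2.** If $\Gamma$ is torsion-free, then for every $m\ge1$ such a set is a union of at most $C_mS^2$ $m$-independent sets. For every $\varepsilon>0$ it is also a union of at most $C_\varepsilon S^2$ sets with Sidon constant at most $1+\varepsilon$.

Theorem 1 and Pisier's characterization give the following.

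**Corollary 3.** Let $\Lambda$ be a set of positive integers and $c>0$. Suppose every finite $A\subset\Lambda$ has a subset of size at least $c|A|$ with distinct subset sums. Then $\Lambda$ is a finite union of sets with distinct subset sums.

The bound in Theorem 1 cannot be replaced by $o(S^2/\log S)$. Indeed, $\{1,\dots,n\}$ has Sidon constant at most $\sqrt n$, by Cauchy–Schwarz and Parseval. Its quasi-independent subsets have size at most $\log_2(n^2+1)$.

We do not address the separate questions of whether Sidon sets are finite unions of $I_0$ sets, or can be dense in the Bohr compactification.

### Method

Two steps of our proof resemble the counting principle in Le's proof that sets denser than lacunary sets are not interpolation sets [Le, §4]. An interpolation set must realize all $2^n$ sign patterns on $n$ of its points, and a structure with too few cells cannot do so. Our two steps are entropy estimates.

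In Lemma 7 we show that a generalized progression of small rank cannot be nearly invariant under most elements of a large Sidon set. A topological Hall theorem then splits the Sidon set into pieces with very few relations.

In Lemma 8 we show that the supports of these few relations cannot follow a random vector. Hence the vectors that are balanced on every support form a convex body of large volume. Brouwer's theorem and a lemma from the recent solution of the Komlós conjecture [GFL, KL] then produce a two-colouring with no monochromatic support.

## 2. Reduction to two propositions

Logarithms are natural and $H$ denotes Shannon entropy. Put
$$\omega(\lambda)=\min(\lambda^{1/4},\lambda^{3/4}),\qquad \varphi(\lambda)=2\log(1+\lambda)+\lambda\log(1+1/\lambda),$$
with $\varphi(0)=0$. Both functions are increasing, and $\varphi/\omega\to0$ at $0$ and at $\infty$.

An integer-valued random variable $Z$ with $\mathbb E|Z|=\lambda$ satisfies
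$$H(Z)\le\varphi(\lambda)\le3\sqrt\lambda. \tag{1}$$
Indeed, the geometric law maximizes entropy for a given mean, so $H(|Z|)\le\log(1+\lambda)+\lambda\log(1+1/\lambda)$. The sign contributes at most $\min(1,\lambda)\log2\le\log(1+\lambda)$. The second inequality follows from $\log(1+x)\le\sqrt x$.

**Definition.** A finite set $E\subset\Gamma$ is *$\delta$-thin* if every random relation $a$ on $E$ with finite first moments satisfies
$$H(a)\le\delta\sum_{e\in E}\omega(\mathbb E|a_e|).$$

**Proposition 4.** Let $0<\delta\le1$. Every finite $E\subset\Gamma\setminus\{0\}$ with Sidon constant at most $S$ is a union of at most $C(\delta)S^2$ sets, each of which is $\delta$-thin or quasi-independent. If $\Gamma$ is torsion-free, all the sets can be taken $\delta$-thin.

**Proposition 5.** For every $m\ge1$ there is $\delta_m\in(0,1]$ such that every $\delta_m$-thin set, in any abelian group, is a union of two $m$-independent sets.

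*Proof of Theorems 1 and 2.* For finite $\Lambda$, the statements about independence follow at once from the propositions. The number of pieces does not depend on $|\Lambda|$, and relations have finite support. Compactness of the space of colourings therefore gives the infinite case.

It remains to check that a finite $(m+1)$-independent set $Q$ has Sidon constant at most $1+1/m$. This is the usual Riesz product argument. Given $(c_e)$, choose $|z_e|=1$ with $c_e\bar z_e=|c_e|$, and form the product of Fejér kernels
$$R(\chi)=\prod_{e\in Q}\ \sum_{|k|\le m}\Big(1-\frac{|k|}{m+1}\Big)(z_e\chi(e))^k\ge0 .$$
Independence gives $\int R=1$ and $\int\chi(e)R(\chi)\,d\chi=\frac m{m+1}\bar z_e$. Hence $\frac m{m+1}\sum|c_e|\le\sup_\chi|\sum c_e\chi(e)|$. ∎

## 3. Decomposition into thin sets

Fix an integer $M\ge3$ and $0<\eta\le1$. Let the variables $\xi_e$ be independent and uniform on $\{0,\dots,M-1\}$. For finite $B\subset\Gamma$ put $X_B=\sum_{e\in B}\xi_e e$. Call a finite set $E$ *rich* if
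$$H(X_B)\ge(\log M-\eta)|B|\qquad\text{for all }B\subset E.$$

**Lemma 6.** Given $0<\delta\le1$, one can choose $M$ and $\eta$, depending only on $\delta$, so that every rich set is $\delta$-thin.

*Proof.* Choose $\lambda_0\in(0,1)$ such that $\varphi\le\delta\omega$ outside $[\lambda_0,1/\lambda_0]$. Put $\eta=\delta\omega(\lambda_0)/2$, and choose $M\ge3$ with $\varphi(1/(\lambda_0M))\le\eta$.

Let $a$ be a random relation on a rich set $E$, independent of $\xi$. Put $\lambda_e=\mathbb E|a_e|$ and $B=\{e:\lambda_0\le\lambda_e\le1/\lambda_0\}$. Let $a'$ be the restriction of $a$ to $E\setminus B$, and let $\zeta=(\xi_e+a_e)_{e\in B}$. Since $a$ is a relation,
$$X_B=\sum_{e\in B}\zeta_e e+\sum_{e\in E\setminus B}a_e e.$$
So $X_B$ is a function of $(\zeta,a')$. It is also a function of $\xi$, and it is independent of $a'$. Therefore
$$H(\zeta)\ge H(\zeta\mid a')=H(X_B)+H(\zeta\mid X_B,a')\ge H(X_B)+H(\zeta\mid\xi,a')=H(X_B)+H(a\mid a').$$

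For a fixed integer $n$, the numbers $\lfloor(i+n)/M\rfloor$ with $0\le i<M$ are all nonnegative or all nonpositive, and their sum is $n$. Hence $\mathbb E|\lfloor\zeta_e/M\rfloor|=\lambda_e/M$. By (1), $H(\zeta_e)\le\log M+\eta$ for $e\in B$.

Richness now gives $H(a\mid a')\le2\eta|B|\le\delta\sum_{e\in B}\omega(\lambda_e)$. Finally, (1) gives $H(a')\le\delta\sum_{e\in E\setminus B}\omega(\lambda_e)$. ∎

The next proof follows Rudin's moment inequality [R] and Chang's use of it [C].

**Lemma 7.** Let $\kappa=\eta^2/(1152M^2S^2\log M)$. Let $A\subset\Gamma\setminus\{0\}$ be finite and nonempty, with Sidon constant at most $S$, and put $r=\lfloor\kappa|A|\rfloor$. Suppose that the torsion subgroup of $\langle A\rangle$ can be generated by $r$ elements. Then for every $N\subset A$ with $|N|\le r$ there is $e\in A\setminus N$ such that $B\cup\{e\}$ is rich for every rich $B\subset N$.

*Proof.* It suffices to find $e\in A\setminus N$ with
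$$H(\xi_e\mid X_{N\cup\{e\}})\le\eta. \tag{2}$$
Indeed, for $B\subset N$, the variable $X_{N\cup\{e\}}$ is $X_{B\cup\{e\}}$ plus independent noise. So (2) gives
$$H(X_{B\cup\{e\}})=H(X_B)+\log M-H(\xi_e\mid X_{B\cup\{e\}})\ge H(X_B)+\log M-\eta.$$

If $r=0$, then $N=\emptyset$ and every $e\in A$ has infinite order, so (2) is trivial. Assume $r\ge1$ and put $q=2r\log M\ge2$. Let $G$ be the dual of $\langle A\rangle$, with Haar probability measure.

*Sign patterns.* Let $F(\chi)=\sum_{e\in A}\chi(e)$. For $s\in\{\pm1\}^A$ let $F_s(\chi)=\sum_{e\in A}s_e\chi(e)$. For each $s$ there is a measure $\mu_s$ on $G$ of norm at most $S$ with $\int\chi(e)\,d\mu_s=s_e$ for all $e\in A$.

Thus $F(\chi)=\int F_s(\chi\chi')\,d\mu_s(\chi')$, and so $\|F\|_q\le S\|F_s\|_q$. Average the $q$-th powers over all $s$ and apply Khintchine's inequality. This gives
$$\|F\|_q\le S\sqrt{q|A|}. \tag{3}$$

*Few cells.* Let $P$ be the law of $X_N$, which has at most $M^r$ atoms. Put
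$$\rho(x)=\sum_y\sqrt{P(y)P(y+x)},\qquad \Phi(\chi)=\Big|\sum_y\sqrt{P(y)}\,\chi(y)\Big|^2 .$$
Then $\rho(x)=\rho(-x)=\int\chi(x)\Phi(\chi)\,d\chi$. Also $\int\Phi=1$ and $0\le\Phi\le M^r$.

Let $1\le c<M$ be an integer. The map $\chi\mapsto\chi^c$ sends Haar measure on $G$ to Haar measure on the annihilator of $\{x\in\langle A\rangle:cx=0\}$. This annihilator has index at most $c^r\le M^r$. By Hölder's inequality and (3),
$$\sum_{e\in A}\rho(ce)=\int F(\chi^c)\Phi(\chi)\,d\chi\le\Big(\int|F(\chi^c)|^q\Phi(\chi)\,d\chi\Big)^{1/q}\le M^{2r/q}\|F\|_q\le3S\sqrt{q|A|}. \tag{4}$$

*Entropy.* For $x_i\ge0$ we have $\log(1+\sum x_i)\le2\log(1+\sum\sqrt{x_i})\le2\sum\sqrt{x_i}$. So for $e\in A\setminus N$, Bayes' formula gives
$$H(\xi_e\mid X_{N\cup\{e\}})=\mathbb E\log\Bigg(1+\sum_{\substack{0\le i<M\\ i\ne\xi_e}}\frac{P(X_N+(\xi_e-i)e)}{P(X_N)}\Bigg)\le4\sum_{c=1}^{M-1}\rho(ce).$$
By (4), the sum of these entropies over $e\in A\setminus N$ is at most
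$$12MS\sqrt{2\kappa\log M}\,|A|=\eta|A|/2.$$
Since $|A\setminus N|\ge|A|/2$, some $e$ satisfies (2). ∎

We use two published results on finite simplicial complexes. A complex is *$n$-conic* if, for every set $U$ of at most $n$ vertices, there is a vertex $v$ such that $\sigma\cup\{v\}$ is a face for every face $\sigma\subset U$. As usual, $(-1)$-connected means nonempty.

**Conic complexes** (Barmak; see [F, §6]). For $n\ge2$, an $n$-conic complex is $(\lfloor n/2\rfloor-1)$-connected.

**Topological Hall theorem** (Aharoni–Haxell [AH], Meshulam [M]; see also [AB]). Suppose the vertices of a complex are partitioned into classes $V_e$, $e\in E$. Suppose that for every nonempty $A\subset E$, the subcomplex induced on $\bigcup_{e\in A}V_e$ is $(|A|-2)$-connected. Then some face contains exactly one vertex from each class.

*Proof of Proposition 4.* Take $M,\eta$ from Lemma 6 and $\kappa$ from Lemma 7, and put $k=\lceil2/\kappa\rceil$. For $\sigma\subset E\times\{1,\dots,2k\}$ write $\sigma_i=\{e:(e,i)\in\sigma\}$.

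Declare $\sigma$ to be a face if $\sigma_i$ is rich for all $i\le k$ and quasi-independent for all $i>k$. This defines a simplicial complex. Let $V_e$ be the set of its vertices with first coordinate $e$.

Fix a nonempty $A\subset E$ and put $r=\lfloor\kappa|A|\rfloor$. We claim that the subcomplex induced on $\bigcup_{e\in A}V_e$ is $2|A|$-conic. Let $U$ be a set of at most $2|A|$ of its vertices. By pigeonhole, each of the ranges $i\le k$ and $i>k$ contains an index with $|U_i|\le r$.

- Suppose the torsion subgroup of $\langle A\rangle$ can be generated by $r$ elements. Take such an index $i\le k$, and take $e$ from Lemma 7 with $N=U_i$.
- Otherwise $\langle A\rangle$ itself cannot be generated by $r$ elements. Take such an index $i>k$, and take $e\in A\setminus\langle U_i\rangle$. Adding $e$ to a quasi-independent subset of $U_i$ preserves quasi-independence.

In both cases $(e,i)$ is the required vertex, and the claim follows.

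The two quoted theorems now give a face $\sigma$ with $\bigcup_i\sigma_i=E$. By Lemma 6 this is the required decomposition, with $2k\le C(\delta)S^2$ pieces.

If $\Gamma$ is torsion-free, the second case never occurs. We then run the same argument using only the indices $i\le k$. ∎

## 4. Balanced vectors have large volume

Fix $m$ and a nonempty finite set $E$. Let $\mathcal T$ be the family of supports of nonzero relations on $E$ with all coefficients bounded in absolute value by $m$. For each $T\in\mathcal T$ fix such a relation $a^T$ with support $T$. To prove Proposition 5 we must two-colour $E$ so that no $T\in\mathcal T$ is monochromatic. We may assume $\mathcal T\ne\emptyset$.

Write $b(T)=\sum_{e\in T}b_e$, and let $\mathbf 1_e$ be the coordinate unit vector. Put $\alpha=1/300$. For $t\in\mathbb R^E$ define
$$\psi_e=(1-|t_e|)_+,\qquad u_e=4^{t_e}2^{-|t_e|},\qquad v_e=4^{-t_e}2^{-|t_e|},\qquad W(t)=\sum_{e\in E}v_e.$$
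In Section 5, $t_e$ will be the height of $e$ relative to a given level.

These weights satisfy
$$\omega(\lambda)\le u_e\lambda+v_e\qquad(\lambda\ge0). \tag{5}$$
Indeed, if $t_e\ge0$, then $v_e=u_e^{-3}$ and $\lambda^{3/4}=(u_e\lambda)^{3/4}v_e^{1/4}$. If $t_e\le0$, then $v_e=u_e^{-1/3}$ and $\lambda^{1/4}=(u_e\lambda)^{1/4}v_e^{3/4}$.

For $b\in(0,\infty)^E$ define the symmetric convex body
$$K_t(b)=\Big\{y\in[-1,1]^E:\ \Big|\sum_{e\in T}\psi_ey_e\Big|\le b(T)\ \text{ for all }T\in\mathcal T\Big\},$$
and let $V_t(b)=2^{-|E|}\operatorname{vol}K_t(b)$.

**Lemma 8.** For every $\gamma>0$ there is $\delta=\delta(m,\gamma)\in(0,1]$ such that, if $E$ is $\delta$-thin, then
$$V_t(\alpha u/2)\ge\exp(-\gamma W(t))\qquad\text{for all }t\in\mathbb R^E.$$

*Proof.* In this proof $C$ denotes absolute constants. Write $W=W(t)$, $\beta=\alpha/4$ and $J=\{e:|t_e|<1\}$. We may assume $J\neq\emptyset$. On $J$ we have $u_e,v_e\ge1/8$, so $|J|\le8W$. Let
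$$D=\Big\{x\in\mathbb R^J:\ \Big|\sum_{e\in T\cap J}\psi_ex_e\Big|\le\beta u(T)\ \text{ for all }T\in\mathcal T\Big\}.$$
Let $y$ be uniform on $[-1,1]^J$, so that $V_t(\alpha u/2)=\mathbb P(y\in2D)$. Let $d(y)$ be the $\ell^1$-distance from $y$ to $D$. We first show that $\mathbb E\,d(y)$ is small.

*Step 1: duality.* For nonnegative numbers $c_T^+,c_T^-$ $(T\in\mathcal T)$ put
$$\ell_e^\pm=\sum_{T\ni e}c_T^\pm,\qquad \ell_e=\ell_e^++\ell_e^-\quad(e\in E),\qquad f_e=\psi_e(\ell_e^+-\ell_e^-)\quad(e\in J).$$
Linear programming duality gives
$$d(y)=\max\Big\{\langle y,f\rangle-\beta\sum_{e\in E}u_e\ell_e:\ c^\pm\ge0,\ \|f\|_\infty\le1\Big\}.$$
The feasible polyhedron does not depend on $y$ and contains no line. Choose the first optimal vertex in a fixed ordering of its vertices. Then $c^\pm$, $\ell$ and $f$ are measurable functions of $y$ taking finitely many values.

Since $d(y)\ge0$ and $\langle y,f\rangle\le|J|$, we have
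$$d(y)\le\langle y,f\rangle,\qquad \sum_{e\in E}u_e\ell_e\le CW,\qquad \sum_{e\in J}(1+\ell_e)\le CW. \tag{6}$$

*Step 2: encoding $f$ by random relations.* We use a version of Maurey's sampling method. Let $n$ be a positive integer. Conditionally on $y$, take independent Poisson variables $\nu_T^{\pm,i}$ with means $c_T^\pm/n$, for $T\in\mathcal T$ and $1\le i\le n^2$. Then
$$a^{\pm,i}=\sum_{T\in\mathcal T}\nu_T^{\pm,i}a^T$$
is a random relation, and $\mathbb E|a_e^{\pm,i}|\le m\,\mathbb E\ell_e$. By thinness, (5) and (6), its unconditional entropy satisfies
$$H(a^{\pm,i})\le\delta\sum_{e\in E}(mu_e\,\mathbb E\ell_e+v_e)\le Cm\delta W. \tag{7}$$

For $e\in J$ put
$$\tilde f_e=\frac{\psi_e}{n}\sum_{i=1}^{n^2}\Big(\mathbb 1[a_e^{+,i}\ne0]-\mathbb 1[a_e^{-,i}\ne0]\Big),$$
and let $\hat f_e$ be the point of $[-1,1]$ nearest to $\tilde f_e$. By (7),
$$H(\hat f)\le Cn^2m\delta W. \tag{8}$$

Given $y$, the variable $\sum_{T\ni e}\nu_T^{\pm,i}$ is Poisson with mean $\mu=\ell_e^\pm/n$. If it equals $0$, then $a_e^{\pm,i}=0$. If it equals $1$, then $a_e^{\pm,i}\ne0$. Hence
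$$\mu-\mu^2\le\mathbb P(a_e^{\pm,i}\ne0\mid y)\le\mu.$$
So, given $y$, the mean of $\tilde f_e$ is within $\ell_e^2/n$ of $f_e$, and its variance is at most $\ell_e/n$. Since $f_e,\hat f_e\in[-1,1]$,
$$\mathbb E\big(|\hat f_e-f_e|\ \big|\ y\big)\le\min(2,\ell_e^2/n)+\sqrt{\ell_e/n}\le3(1+\ell_e)/\sqrt n.$$
By (6),
$$\mathbb E\|\hat f-f\|_1\le CW/\sqrt n. \tag{9}$$

*Step 3: few patterns cannot follow $y$.* Let $\pi$ be the law of $\hat f$. For $\lambda>0$, Jensen's inequality gives
$$\lambda\,\mathbb E\langle y,\hat f\rangle-H(\hat f)=\mathbb E\log\big(\pi(\hat f)\exp(\lambda\langle y,\hat f\rangle)\big)\le\log\sum_g\pi(g)\,\mathbb E\exp(\lambda\langle y,g\rangle)\le\frac{\lambda^2|J|}2 .$$
Optimizing over $\lambda$, we get $\mathbb E\langle y,\hat f\rangle\le\sqrt{2|J|H(\hat f)}$. Together with (6), (8) and (9), this yields
$$\mathbb E\,d(y)\le C\theta W,\qquad\text{where }\theta=n^{-1/2}+n\sqrt{m\delta}. \tag{10}$$

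*Step 4: from distance to volume.* Put $\tau=\beta/8$. Since $u_e\ge1/8$ on $J$, we have $[-\tau,\tau]^J\subset D$.

Write $y=x+z$ with $x\in D$ and $\|z\|_1=d(y)$, and round $z/\tau$ toward zero. This shows that some $k\in\mathbb Z^J$ with $\|k\|_1\le d(y)/\tau$ satisfies $y\in\tau k+2D$. Let $k(y)$ be such a vector of least $\ell^1$-norm, with ties broken lexicographically.

By the Brunn–Minkowski inequality, the even function $x\mapsto\mathbb P(y\in x+2D)$ is log-concave. It is therefore largest at $x=0$. So every value of $k(y)$ has probability at most $\mathbb P(y\in2D)$. By (1), Cauchy–Schwarz and (10),
$$-\log\mathbb P(y\in2D)\le H(k)\le3\sum_{e\in J}\sqrt{\mathbb E|k_e|}\le3\sqrt{|J|\,\mathbb E\|k\|_1}\le C\sqrt\theta\,W.$$
Choose $n$ large and then $\delta$ small, so that $C\sqrt\theta\le\gamma$. ∎

We next convert large volume into near-invariance under most coordinate shifts. Write $K_t=K_t(\alpha u)$ and
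$$\Delta_e(t)=\frac{\operatorname{vol}\big((K_t+\frac13\mathbf 1_e)\setminus K_t\big)}{\operatorname{vol}K_t}.$$
If $|t_e|\ge1$, the only constraint involving $y_e$ is $|y_e|\le1$, so $\Delta_e(t)=1/6$.

The function $\Delta_e$ is continuous. Indeed, $K_t$ is cut out of the cube by finitely many inequalities with continuous coefficients and positive right-hand sides. So it has positive volume, and its indicator function depends continuously on $t$ in $L^1$.

**Lemma 9.** There is $\delta_m\in(0,1]$ such that, if $E$ is $\delta_m$-thin, then
$$\sum_{e\in E}\big(\Delta_e(t)-\tfrac16\big)_+\le\frac{W(t)}{400}\qquad\text{for all }t\in\mathbb R^E.$$

*Proof.* Apply Lemma 8 with $\gamma=1/640000$. Fix $t$, and write $V=V_t$ and $b=\alpha u$.

By Brunn–Minkowski, $\log V$ is concave on $(0,\infty)^E$. It is also nondecreasing in each variable. Hence it has a supergradient $g\ge0$ at $b$. We have $\log V(b/2)\le\log V(b)-\langle g,b\rangle/2$ and $V(b)\le1$, so
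$$\langle g,b\rangle\le2\gamma W(t). \tag{11}$$

Fix $e$. For $0<s\le1$ let
$$\Delta^{(s)}=\operatorname{vol}\big((K_t+s\mathbf 1_e)\setminus K_t\big)\big/\operatorname{vol}K_t .$$
This is the total variation distance between the uniform measure on $K_t$ and its translate. It is therefore subadditive in $s$.

Under the uniform measure on $K_t$, the coordinate $y_e$ has an even log-concave density on $[-1,1]$. So the event $y_e>1-s$ has probability at most $s/2$. If $y\in K_t$ and $y_e\le1-s$, then $y+s\mathbf 1_e$ lies in $K_t(b+s\psi_e\mathbf 1_e)$, a body containing $K_t$. Hence
$$\Delta^{(s)}\le\frac s2+\frac{V(b+s\psi_e\mathbf 1_e)}{V(b)}-1\le\frac s2+\exp(s\psi_eg_e)-1.$$
Now use $\Delta_e(t)\le n\Delta^{(1/(3n))}$ and let $n\to\infty$. This gives $\Delta_e(t)\le\frac16+\frac13\psi_eg_e$.

Since $\psi_e\le8u_e=8b_e/\alpha$, inequality (11) gives
$$\sum_e\big(\Delta_e(t)-\tfrac16\big)_+\le\frac{16\gamma}{3\alpha}W(t)=\frac{W(t)}{400}.\qquad∎$$

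## 5. Two-colouring a thin set

From now on $E$ is $\delta_m$-thin. Lemma 9 controls the shifts on average. We now choose heights that control all of them at once. For $h\in\mathbb R^E$ and $j\in\mathbb Z$ write $h-j=(h_e-j)_{e\in E}$. We use the elementary bound
$$\sum_{j\in\mathbb Z}2^{-|x-j|}\le3\qquad(x\in\mathbb R). \tag{12}$$

**Lemma 10.** There is $h\in\mathbb R^E$ such that $\Delta_e(h-j)<1/3$ for all $e\in E$ and $j\in\mathbb Z$.

*Proof.* Put
$$p_e(h)=\sum_{j\in\mathbb Z}\big(\Delta_e(h-j)-\tfrac16\big)_+,\qquad\Theta(h)=\sum_{e\in E}4^{-h_e}.$$
The $j$-th term of $p_e$ vanishes unless $|h_e-j|<1$. Hence $p_e$ is continuous, and $4^{-h_e}\le4\cdot4^{-j}$ whenever that term is nonzero. By Lemma 9 and (12),
$$\sum_e4^{-h_e}p_e(h)\le\frac1{100}\sum_j4^{-j}W(h-j)=\frac1{100}\sum_e4^{-h_e}\sum_j2^{-|h_e-j|}\le\frac3{100}\Theta(h). \tag{13}$$

Choose $L>0$ with $|E|4^{-L}\le1/2$. Define a continuous self-map of $[0,L]^E$ by replacing each $h_e$ with the point of $[0,L]$ nearest to $h_e+\frac18-p_e(h)$. By Brouwer's theorem it has a fixed point $h$. At this point, $p_e(h)>1/8$ implies $h_e=0$, and $p_e(h)<1/8$ implies $h_e=L$.

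Suppose that some $p_e(h)>1/8$. Then $\Theta(h)\ge1$, so the elements of height $L$ contribute at most half of $\Theta(h)$. Every other element $e'$ has $p_{e'}(h)\ge1/8$. So the left side of (13) is at least $\Theta(h)/16$, a contradiction.

Thus all $p_e(h)\le1/8$. Consequently $\Delta_e(h-j)\le\frac16+\frac18<\frac13$. ∎

For a finitely supported probability distribution $P$ on $\mathbb R^d$, write $\mu(P)$ for its mean, and put $\mathrm{TV}(P,w)=\frac12\sum_x|P(x)-P(x-w)|$.

The next lemma is due to Karingula and Lovett [KL], who simplified an argument of Guo, Fang and Lu [GFL]. We include their proof.

**Lemma 11.** If $\mathrm{TV}(P,6w_i)\le1/3$ for $i=1,\dots,n$, then there are signs $\varepsilon_i\in\{\pm1\}$ with
$$\mu(P)+\sum_i\varepsilon_iw_i\in\operatorname{conv}(\operatorname{supp}P).$$

*Proof.* Induct on $n$, for all $d$ simultaneously. The case $n=0$ is clear. Let $w=w_n$, and define a distribution $Q$ on $\mathbb R^d\times\{0,1\}$ by
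$$Q(x,0)=\tfrac12\max\{P(x+3w),P(x-3w)\},\qquad Q(x,1)=\tfrac12\min\{P(x+3w),P(x-3w)\}.$$
Its mean is $(\mu(P),p)$, where $p=\frac12(1-\mathrm{TV}(P,6w))\ge\frac13$.

Sorting two pairs of numbers does not increase their $\ell^1$-distance. Hence $\mathrm{TV}(Q,(6w_i,0))\le1/3$ for $i<n$. By induction there are signs such that $z=\mu(P)+\sum_{i<n}\varepsilon_iw_i$ satisfies $(z,p)\in\operatorname{conv}(\operatorname{supp}Q)$. In a convex combination representing $(z,p)$, the points $(x,1)$ have total weight $p$.

For each point $(x,0)$ in the combination, move $x$ to one of $x\pm3w$ that lies in $\operatorname{supp}P$. This changes $z$ by $sw$, where $|s|\le3(1-p)\le2$.

For each point $(x,1)$, both of $x\pm3w$ lie in $\operatorname{supp}P$. Moving these points within their segments $[x-3w,x+3w]$ can add any $s'w$ with $|s'|\le1\le3p$.

Choose $s'$ so that $s+s'\in\{\pm1\}$. Then $z+(s+s')w\in\operatorname{conv}(\operatorname{supp}P)$. ∎

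*Proof of Proposition 5.* Take $h$ from Lemma 10, and partition $E$ into the levels
$$E_j=\{e:\ j-\tfrac12<h_e\le j+\tfrac12\},\qquad j\in\mathbb Z.$$

Fix $j$, and let $P$ be uniform on $K_{h-j}\cap\frac1{3n}\mathbb Z^E$. By symmetry it has mean $0$. As $n\to\infty$, we have $\mathrm{TV}(P,\frac13\mathbf 1_e)\to\Delta_e(h-j)<1/3$. So for large $n$, Lemma 11 applies to the vectors $\frac1{18}\mathbf 1_e$ with $e\in E_j$. It gives signs $(\varepsilon_e)_{e\in E_j}$ such that
$$\frac1{18}\sum_{e\in E_j}\varepsilon_e\mathbf 1_e\in K_{h-j}.$$
By the definition of $K_{h-j}$, every $T\in\mathcal T$ satisfies
$$\Big|\sum_{e\in T\cap E_j}\varepsilon_e(1-|h_e-j|)\Big|\le18\alpha\sum_{e\in T}4^{h_e-j}\,2^{-|h_e-j|}. \tag{14}$$

Doing this for every $j$ assigns a sign to every element of $E$. For $e\in E_j$ put $\lambda_e=4^j(1-|h_e-j|)$. Since $|h_e-j|\le1/2$, we have $\lambda_e\ge\frac14\,4^{h_e}$.

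Multiply (14) by $4^j$, sum over $j$, and use (12). For every $T\in\mathcal T$ we obtain
$$\Big|\sum_{e\in T}\varepsilon_e\lambda_e\Big|\le54\alpha\sum_{e\in T}4^{h_e}\le\frac{216}{300}\sum_{e\in T}\lambda_e<\sum_{e\in T}\lambda_e .$$
So both signs occur on every $T\in\mathcal T$. Hence $\{e:\varepsilon_e=1\}$ and $\{e:\varepsilon_e=-1\}$ are both $m$-independent. ∎

This completes the proofs of Theorems 1 and 2.
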